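\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@{.5\linespacing}{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exemple}{Example}

\title[Levi-flat hypersurfaces of K3 surfaces]{Every analytic Levi-flat hypersurface of a K3 surface is fibred, a scroll or a minimal nilmanifold}
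\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the compact real analytic Levi-flat hypersurfaces of K3 surfaces, projective or not. Such a hypersurface is a circle of fibres of an elliptic fibration, a scroll in a Kummer surface, or a $3$-torus or Heisenberg nilmanifold with dense leaves and no holonomy. It follows that in almost every K3 surface all Levi-flat hypersurfaces are linear. By contrast, a K3 surface which is generic in the sense of Baire contains no linear one; this answers a question of Lequen. The proof combines a convexity theorem of Canales with a Chern number inequality, obtained from a vortex equation with a pole along the hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

A real hypersurface of a complex surface is \emph{Levi-flat} if it is foliated by complex curves. In this text, Levi-flat hypersurfaces are always non-singular, compact, connected and real analytic. Their leaves can behave in very different ways \cite{Canales}. They may all be compact, they may spiral towards compact leaves \cite{Nemirovskii}, they may be dense and quasi-periodic, or they may be \emph{chaotic}, meaning that there is no transverse invariant measure. The basic problem is to find out which behaviours occur in a given surface. The chaotic one is the hardest to exclude, and it is the one at stake in the problem of Levi-flat hypersurfaces in $\PP^2(\C)$ \cite{Cerveau,LinsNeto}. Restrictions on the topology and on the transverse structure were obtained in \cite{DeroinDupont,Canales,AdachiBiard}, and the case of complex tori was studied by Ohsawa \cite{OhsawaTori}.

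For K3 surfaces, previous work consists mainly of constructions. Besides the examples coming from elliptic fibrations, there are those of Ohsawa in Kummer surfaces \cite{OhsawaKummer} and those that Koike and Uehara obtain by gluing \cite{KoikeUehara}. The latter are \emph{linear}, that is, CR-isomorphic to the quotient of $\C\times\R$ by a lattice. Using the ergodicity of the modular group, Lequen \cite{Lequen} proved that almost every K3 surface contains infinitely many linear Levi-flat hypersurfaces. He asked whether some K3 surface contains none.

Our main result describes all the Levi-flat hypersurfaces of all K3 surfaces.

\begin{thm}\label{thm:classification}
Let $M$ be a Levi-flat hypersurface of a K3 surface $X$. Then $M$ carries a transverse invariant measure. More precisely:
\begin{enumerate}
\item[(a)] If all the leaves are compact, $M$ is the preimage, under an elliptic fibration $X\to\PP^1$, of an analytic Jordan curve avoiding the critical values.
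\item[(b)] If some leaves but not all are compact, $M$ is a \emph{scroll}: $X$ is the Kummer surface of a torus $A$ with a surjective homomorphism $p\colon A\to B$ onto an elliptic curve, and $M$ is the image of a compact hypersurface of $A\setminus A[2]$. This hypersurface is invariant under a circle subgroup of $\ker p$. Its foliation is defined by $d\zeta+p^*\theta$, where $d\zeta$ is a holomorphic form on $A$ which is non-zero on $\ker p$, and $\theta$ is a meromorphic form on $B$ with simple poles.
\item[(c)] If no leaf is compact, all the leaves are dense and without holonomy, and $M$ is diffeomorphic to the $3$-torus or to a Heisenberg nilmanifold.
\end{enumerate}
\end{thm}

The three cases occur, by the constructions recalled above. The first assertion is the most delicate one, especially for projective $X$. Indeed it contains the difficulty of the plane, since a Levi-flat hypersurface of $\PP^2(\C)$ would lift, under a generic finite projection, to a chaotic one in every projective K3 surface.

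We then turn to linear hypersurfaces. Let $(\Lambda,q)$ be the K3 lattice and let $L\in\Lambda$ be either zero or of positive square. Put
\[
\D_L=\{[\sigma]\in\PP(\Lambda\otimes\C)\,:\,q(\sigma,\sigma)=0,\ q(\sigma,\bar\sigma)>0,\ q(\sigma,L)=0\}.
\]
Thus $\D_0$ is the whole period domain, and the other $\D_L$ parametrize projective K3 surfaces, for instance quartics. By the Torelli theorem and the surjectivity of the period map, each $\xi\in\D_L$ is the period of a K3 surface $X_\xi$, unique up to isomorphism. Measure and category give opposite answers.

\begin{thm}\label{thm:linear}
\begin{enumerate}
\item For almost every $\xi\in\D_L$, every Levi-flat hypersurface of $X_\xi$ is linear, with dense leaves.
\item The set of $\xi\in\D_L$ such that $X_\xi$ contains a linear Levi-flat hypersurface is meagre.
\end{enumerate}
\end{thm}

Hence the hypersurfaces found by Lequen are of the only kind that exists in almost every K3 surface, and his ``almost every'' cannot be replaced by ``every''. The argument also gives an explicit example.

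\begin{coro}\label{coro:seven}
The K3 surface of Picard number $20$ with transcendental lattice $\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right)$ contains no linear Levi-flat hypersurface.
\end{coro}

To exclude a chaotic hypersurface, we start from a theorem of Canales \cite{Canales}, which rests on work of Deroin--Kleptsyn and of Brunella. It allows us to extend the foliation to $X$. After contracting the curves that miss $M$, we show that the normal bundle of the foliation is nef, while its square is non-positive. The latter inequality is modelled on Simpson's inequality for systems of Hodge bundles \cite{Simpson}. As in Donaldson's work \cite{Donaldson}, the presence of a boundary replaces stability, and the metric blows up along this boundary in the manner of Loewner and Nirenberg \cite{LoewnerNirenberg}.

One point remains open. In case (c), we prove that the invariant measure is analytic only for $3$-tori satisfying a Diophantine condition.

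\paragraph{Organization of the article.} Section \ref{sec:prelim} fixes the notation and gathers elementary facts. Section \ref{sec:measure} proves that an invariant measure exists, and Section \ref{sec:classification} completes the proof of Theorem \ref{thm:classification}. Theorem \ref{thm:linear} and Corollary \ref{coro:seven} are proved in Section \ref{sec:linear}. The vortex equation is solved in the appendix.

\section{Levi-flat hypersurfaces in K3 surfaces}\label{sec:prelim}

From now on $X$ is a K3 surface, $\sigma$ is a non-zero holomorphic $2$-form on $X$, and $M\subset X$ is a Levi-flat hypersurface. We refer to \cite{BHPV,Huybrechts} for the standard facts on K3 surfaces and to \cite{Brunella} for those on holomorphic foliations.

\paragraph{The foliation.} Near each point of $M$ there are holomorphic coordinates $(z,w)$, with $w=x+iy$, in which $M=\{y=0\}$. Since $X$ is simply connected, $M$ separates it into two domains $X^\pm=\{\pm\rho>0\}$, where $\rho$ is smooth and $d\rho\neq0$ along $M$. We take $y>0$ on $X^+$. Two transverse coordinates are then related by $w'=\varphi(w)$, with $\varphi$ real and increasing on the real axis. The forms $dw$ define a holomorphic foliation $\F$ near $M$. We write $N$ for its normal bundle and $T_\F$ for its tangent bundle. The form $\sigma$ identifies $T_\F$ with $N^*$. On $M$, the bundle $N$ is the complexification of a trivial real line bundle, so $T_\F|_M$ is topologically trivial.

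\begin{lem}\label{lem:curve}
An irreducible curve $C\subset X$ having a non-empty open subset in $M$ is a leaf, and a smooth fibre of an elliptic fibration of $X$.
\end{lem}
\begin{proof}
By analyticity $C\subset M$. The function $w$ is real on each local branch of $C$, hence constant, so $C$ is a leaf and is smooth. Its normal bundle is flat, so $C^2=0$. Thus $C$ has genus one, and on a K3 surface it moves in a base point free pencil.
\end{proof}

\paragraph{Ahlfors classes.} Consider the map
\[
\iota\colon H^1(M,\R)\simeq H_2(M,\R)\longrightarrow H_2(X,\R)\simeq H^2(X,\R),
\]
and let $W(M)=\iota(H^1(M,\Z))$. This subgroup is isotropic, because $M$ can be pushed off itself. The periods of a non-zero transverse invariant measure $\nu$ define a class $t\in H^1(M,\R)$. Up to sign, its image $\iota(t)$ is the class of the closed positive current obtained by integrating the leaves against $\nu$. It is therefore a non-zero class of type $(1,1)$, called the \emph{Ahlfors class}. The intersection form on $H^{1,1}(X,\R)$ has signature $(1,19)$, so its isotropic subspaces have dimension at most one. Hence
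\begin{equation}\label{eq:ahlfors}
\R\,\iota(t)=(W(M)\otimes\R)\cap H^{1,1}(X,\R).
\end{equation}

\paragraph{Linear hypersurfaces.}
\begin{defn}
The hypersurface $M$ is \emph{linear} if there are a lattice $\Gamma\subset\C\times\R$ and an analytic diffeomorphism $(\C\times\R)/\Gamma\to M$ which sends the images of the planes $\C\times\{x\}$ holomorphically onto the leaves.
\end{defn}
Such a diffeomorphism extends to a holomorphic embedding of the slab
\[
S(\Gamma,\varepsilon)=\{(z,w)\in\C^2\,:\,|\im w|<\varepsilon\}/\Gamma
\]
for small $\varepsilon$. Let $t$ be the class of $dx$. The leaves are all compact if the line $\R t$ is rational, and all dense otherwise.

\begin{lem}\label{lem:linear}
Let $M$ be linear.
\begin{enumerate}
\item If the leaves are dense, $\iota$ is injective.
\item If the leaves are compact, they are fibres of an elliptic fibration whose smooth fibres are all isomorphic to $\C/\Gamma_0$, where $\Gamma_0=\Gamma\cap\C$. The periods of $\sigma$ on $W(M)$ form the set $c\,\Gamma_0$, for some $c\in\C$.
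\end{enumerate}
\end{lem}
\begin{proof}
Write $\sigma=g\,dz\wedge dw$ on the slab. If the leaves are dense, $g$ is constant by the maximum principle. The kernel of $\sigma\circ\iota$ is then $\R t$, and $\iota(t)\neq0$.

If the leaves are compact, Lemma \ref{lem:curve} shows that they are fibres of one fibration, whose $j$-invariant is constant on a curve, hence constant. Write $\Gamma=\Gamma_0\oplus\Z\delta$. The function $g$ depends only on $w$. So $\sigma$ has period $0$ on a leaf, and period $\gamma\int_0^{t(\delta)}g(x)\,dx$ on the torus spanned by $\gamma\in\Gamma_0$ and $\delta$.
\end{proof}

\paragraph{Isotrivial fibrations and scrolls.} An elliptic fibration whose smooth fibres are all isomorphic to $E$ is locally trivial over its regular values. Its monodromy lies in the finite group $\operatorname{Aut}(E,0)$.

\begin{lem}\label{lem:kummer}
Let $\pi\colon X\to\PP^1$ be such a fibration, with monodromy in $\{\pm1\}$. Then $X$ is the Kummer surface of a torus $A$, and $\pi$ is the map to $B/\pm1$ induced by a homomorphism $p\colon A\to B$ onto an elliptic curve, with connected fibres.
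\end{lem}
\begin{proof}
A K3 surface has no multiple fibres, so by Kodaira's classification all the singular fibres have type $I_0^*$. There are four of them, as the Euler number is $24$. Their components of multiplicity one are sixteen disjoint $(-2)$-curves. By Nikulin's theorem \cite{Nikulin}, these are the exceptional curves of a Kummer structure on $X$. Since $\pi$ contracts them, it lifts to a holomorphic map $A\to\PP^1$, and $p$ is the Stein factorization of this map.
\end{proof}

\begin{exemple}
Here is a scroll, of the kind considered in \cite{Nemirovskii,OhsawaKummer}. Let $A=E\times B$ with $E=\C/(\Z+2i\pi\Z)$. Let $g=i(1+s\wp')/(1-s\wp')$, where $\wp$ is the Weierstrass function of $B$ and $s$ is generic, so that the zeros and poles of $g$ are simple. The closure of $\{\im(e^\zeta g)=0\}$ is a Levi-flat hypersurface, with foliation $d\zeta+dg/g$. It is invariant under $-1$ because $g(b)g(-b)=-1$. It avoids $A[2]$, where $e^\zeta$ is real and $g=\pm i$.
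\end{exemple}

\section{Existence of an invariant measure}\label{sec:measure}

In this section we prove the first assertion of Theorem \ref{thm:classification}. We need to work on a surface $Y$ with isolated quotient singularities. Forms, metrics and foliations on $Y$ are understood in the uniformizing charts. A singular holomorphic foliation is then given by a section $\omega$ of $\Omega^1_Y\otimes N$ with isolated zeros, where $N$ is an orbifold line bundle.

\paragraph{A Chern number inequality.}
\begin{prop}\label{prop:inequality}
Let $\F$ be a singular holomorphic foliation on a compact connected complex surface $Y$ with isolated quotient singularities. Let $M=\{\rho=0\}$ be a non-empty real analytic hypersurface, with $\rho$ smooth and $d\rho\neq0$ along $M$. Suppose that $M$ is invariant under $\F$ and avoids the singular points of $Y$ and of $\F$. Then $N^2\leq0$.
\end{prop}

To a metric $h$ on $N$, defined over $Y\setminus M$, we associate the forms
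\[
\Theta=\ddb\log h,\qquad \beta=h\,i\omega\wedge\bar\omega,\qquad J=\Theta^2-2\,\ddb\beta .
\]
Here $h$ is identified with its weight in a local holomorphic frame, so $\Theta$ is the opposite of the curvature. Near a regular point of $\F$, choose the frame in which $\omega=dw$ and write $h=e^\psi$. Then $\beta=e^\psi i\,dw\wedge d\bar w$ and $\beta^2=0$. Moreover $\ddb\beta=(\Theta+i\partial\psi\wedge\bar\partial\psi)\wedge\beta$, a computation familiar from \cite{Demailly}. Therefore
\begin{equation}\label{eq:J}
J=(\Theta-\beta)^2-2\,i\partial\psi\wedge\bar\partial\psi\wedge\beta .
\end{equation}
Fix a positive $(1,1)$-form $H$ on $Y$. A real $(1,1)$-form whose product with $H$ vanishes has non-positive square. So $J\leq0$ as soon as $h$ satisfies the \emph{vortex equation}
\begin{equation}\label{eq:vortex}
(\Theta-\beta)\wedge H=0 .
\end{equation}

We look for a solution asymptotic to the Poincar\'e metric $|dw|^2/2y^2$ on both sides of $M$. If $\varphi$ is holomorphic and real on the real axis, then $\im\varphi(w)=y\varphi'(x)+O(y^3)$ and $|\varphi'(w)|^2=\varphi'(x)^2+O(y^2)$. The logarithm of the ratio of two such local metrics is thus $y^2$ times a function which is smooth across $M$. Gluing the logarithms by a partition of unity, we get a metric $h_0$ on $N$ over $Y\setminus M$ whose weight near $M$ is
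\[
\psi_0=-\log(2y^2)+y^2k,\qquad k\text{ smooth across }M .
\]
Let $\Theta_0,\beta_0,J_0$ be the associated forms. Since $\ddb(-\log 2y^2)=i\,dw\wedge d\bar w/2y^2$, the form $F_0=\Theta_0-\beta_0$ extends smoothly to $Y$. Since $\partial\psi_0/\partial z=y^2\partial k/\partial z$, formula \eqref{eq:J} shows that $J_0$ also extends smoothly.

\begin{lem}\label{lem:model}
We have $\int_YJ_0=4\pi^2N^2$.
\end{lem}
\begin{proof}
The metric $h_1=\rho^2h_0$ extends to a smooth metric on $Y$, so $\int_Y\Theta_1^2=4\pi^2N^2$. On $Y\setminus M$ we have $J_0-\Theta_1^2=d\Xi$, where
\[
\Xi=-i\bar\partial\log\rho^2\wedge(\Theta_0+\Theta_1)-2i\bar\partial\beta_0 .
\]
For small $s\neq0$, let $m(s)$ be the integral of $\Xi$ over the boundary of $\{\rho\leq s\}$. The form $\rho^3\Xi$ is smooth on $Y$, so $s^3m(s)$ extends smoothly at $0$. The form $d\Xi$ is bounded, so $m$ is bounded on each side of $0$, by Stokes' formula. By Taylor's formula, $m$ then extends continuously at $0$. Hence $\int_{|\rho|\geq s}d\Xi=m(-s)-m(s)$ tends to $0$ with $s$.
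\end{proof}

The next lemma is proved in the appendix.

\begin{lem}\label{lem:vortex}
There is a smooth real function $u$ on $Y\setminus M$ such that $h=e^uh_0$ satisfies \eqref{eq:vortex} and such that, for some constant $C$ and all small $\delta>0$,
\[
|u|\leq C|\rho|^{7/4},\qquad \int_{\delta\leq|\rho|\leq2\delta}|\nabla^2u|\,H^2\leq C\delta^{3/4}.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:inequality}]
For the metric $h$ of Lemma \ref{lem:vortex} we have $J\leq0$. Moreover $J-J_0=\ddb R$, with
\[
R=u\,(2\Theta_0+\ddb u)-2(e^u-1)\beta_0=2uF_0+u\,\ddb u-2(e^u-1-u)\beta_0 .
\]
Let $\chi_\delta=\chi(|\rho|/\delta)$, where $\chi\geq0$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The form $\ddb\chi_\delta$ is $O(\delta^{-2})$. It is supported in $\{\delta\leq|\rho|\leq2\delta\}$, a set of volume $O(\delta)$ on which $\beta_0=O(\delta^{-2})$. Hence
\[
\Big|\int_Y\chi_\delta(J-J_0)\Big|=\Big|\int_Y\ddb\chi_\delta\wedge R\Big|
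\leq C'\delta^{-2}\big(\delta^{7/4}\delta+\delta^{7/4}\delta^{3/4}+\delta^{7/2}\delta^{-2}\delta\big)=O(\delta^{1/2}).
\]
Letting $\delta$ tend to $0$ gives $\int_YJ_0\leq0$, and Lemma \ref{lem:model} concludes.
\end{proof}

\paragraph{Extension of the foliation.} We return to the K3 surface $X$. Until the end of this section we suppose, for a contradiction, that $M$ has no transverse invariant measure. In particular it has no compact leaf.

\begin{thm}[Canales {\cite[Theorem 4.1]{Canales}}]
If a compact real analytic Levi-flat hypersurface of a compact complex surface has no transverse invariant measure, the components of its complement are modifications of Stein spaces.
\end{thm}

It follows that $X\setminus M$ contains only finitely many irreducible compact curves $E_1,\dots,E_r$, and that their intersection matrix is negative definite. They are thus $(-2)$-curves forming ADE configurations. Contracting them gives a surface $Y$ whose singularities are quotients of $\C^2$ by finite subgroups of $SL_2(\C)$. The images of $X^\pm$ in $Y$ are normal Stein surfaces.

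The foliation $\F$ extends to a singular holomorphic foliation of $X$. For algebraic $X$ this is in \cite{Canales}, and we recall the argument, which works in general. Choose holomorphic functions $f_1,f_2$ on $X^+$ with $df_1\wedge df_2\not\equiv0$. On a collar of $M$ in $X^+$, the foliation is defined either by $df_1$ or by $df_2-g\,df_1$, with $g$ meromorphic. On a connected normal Stein surface, a meromorphic function on the complement of a compact set extends to the whole surface if this complement is connected \cite[Theorem 2.2]{MerkerPorten}. So $\F$ extends to $X^+$, and likewise to $X^-$.

We keep the notation $\F$ and $N$ for the extension. By Lemma \ref{lem:curve}, \emph{every irreducible invariant curve is one of the $E_i$}.

\paragraph{Positivity of the normal bundle.} For $D\in H^{1,1}(X,\R)$, let $D'=D+\sum a_iE_i$ be its projection on the orthogonal complement of the $E_i$. If $D\cdot E_i\geq0$ for all $i$, then all the $a_i$ are non-negative, because the intersection matrix is negative definite. Put $P=N'$; it is a rational class.

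The foliation $\F$ induces a foliation of $Y$, since in a uniformizing chart it extends across the origin. Let $\bar N$ be its normal bundle. A power $\bar N^m$ is a genuine line bundle. Its pull-back to $X$ agrees with $N^m$ off the $E_i$ and has degree zero on them, so it has class $mP$. Proposition \ref{prop:inequality} therefore gives
\begin{equation}\label{eq:P2}
P^2\leq0 .
\end{equation}

We call a class \emph{nef} if it lies in the closure of the K\"ahler cone. On a K3 surface, this means that it lies in the closed positive cone and is non-negative on all curves.

\begin{lem}\label{lem:psef}
If $N_\G$ is the normal bundle of any singular holomorphic foliation $\G$ of $X$, then $N_\G'\cdot\kappa\geq0$ for every nef class $\kappa$.
\end{lem}
\begin{proof}
By Yau's theorem every K\"ahler class contains a Ricci-flat metric, so $TX$ is semistable of degree zero for every K\"ahler class. Since $N_\G^*\simeq T_\G$ is a subsheaf of $TX$, the class $N_\G$ is non-negative on the nef cone. Now $\kappa'=\kappa+\sum a_iE_i$ with $a_i\geq0$. This class is non-negative on all curves and on K\"ahler classes, and $\kappa'^2\geq\kappa^2\geq0$. So it is nef, and $N_\G'\cdot\kappa=N_\G\cdot\kappa'\geq0$.
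\end{proof}

\begin{lem}\label{lem:nef}
The class $P$ is nef.
\end{lem}
\begin{proof}
We first show that $P\cdot C\geq0$ for every irreducible curve $C$. We may assume that $C$ is not one of the $E_i$, so that it is not invariant. If $C'^2\geq0$, the effective class $C'$ is nef, and $P\cdot C=P\cdot C'\geq0$ by Lemma \ref{lem:psef}. Suppose that $C'^2<0$. Let $\bar C$ be the image of $C$ in $Y$, and let $f$ be a reduced equation of $\bar C$ in a uniformizing chart. The form $\sigma$ induces a nowhere vanishing $2$-form on $Y$. The functions $(\omega\wedge df)/\sigma$ define a section of $\bar N\otimes\mathcal O(\bar C)$ over $\bar C$, which is non-zero because $C$ is not invariant. Taking degrees gives $P\cdot C+C'^2\geq0$, so $P\cdot C>0$.

Now fix a K\"ahler class $\kappa$. Let $s_0\geq0$ be the least number such that $P+s\kappa$ lies in the open positive cone for all $s>s_0$. The class $D=P+s_0\kappa$ is nef. If $s_0>0$, then $0=D^2=D\cdot P+s_0D\cdot\kappa$, and both terms are non-negative by Lemma \ref{lem:psef}. So $D\cdot\kappa=0$, whence $D=0$ and $P\cdot\kappa<0$. This contradicts Lemma \ref{lem:psef}, so $s_0=0$.
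\end{proof}

\paragraph{End of the argument.} By \eqref{eq:P2} and Lemma \ref{lem:nef}, the class $P$ is nef, rational and of square zero.

Suppose first that $P\neq0$. Then $P$ is a positive multiple of the class $f$ of the fibres of an elliptic fibration. Let $\G$ be the foliation by these fibres. It differs from $\F$, which has no compact leaf in $M$. The tangency divisor $D$ of $\F$ and $\G$ is effective or zero, and its class is $N+N_\G$ because $K_X$ is trivial. We have $f\cdot E_i=0$, hence $N\cdot f=P\cdot f=0$. We also have $N_\G\cdot f=0$. So every component of $D$ lies in a fibre. Such a component is invariant under $\G$, hence under $\F$, and is therefore one of the $E_i$. It follows that $P+N_\G'=0$. By Lemma \ref{lem:psef}, $P\cdot\kappa\leq0$ for every K\"ahler class $\kappa$, which is absurd.

Hence $P=0$, and a power of $N$ is holomorphically trivial off the $E_i$. Near $M$, the bundle $N$ thus has a metric whose weights $e^\psi$, in the frames $\partial/\partial w$, are such that $\psi$ is pluriharmonic. The local forms $e^{\psi/2}dx$ glue to a $1$-form $\eta$ on $M$ defining the foliation. The local forms $i\bar\partial(e^{\psi/2})\wedge dx$ glue to a $2$-form on $M$, whose differential is
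\[
\tfrac14\,e^{\psi/2}\,|\partial\psi/\partial z|^2\;i\,dz\wedge d\bar z\wedge dx .
\]
By Stokes' formula, $\partial\psi/\partial z$ vanishes on $M$. So $\eta$ is closed and defines a transverse invariant measure. This contradiction proves the first assertion of Theorem \ref{thm:classification}.

\section{Classification of the hypersurfaces}\label{sec:classification}

\paragraph{Near a compact leaf.} Suppose that $M$ has a compact leaf $C$, and let $\pi\colon X\to\PP^1$ be the elliptic fibration given by Lemma \ref{lem:curve}. Any other compact leaf is disjoint from $C$, so it is also a fibre of $\pi$. If $\F$ is everywhere tangent to $\pi$, Lemma \ref{lem:curve} shows that $M$ is a union of smooth fibres, and we are in case (a). We assume from now on that $\F$ is not everywhere tangent to $\pi$.

\begin{lem}\label{lem:local}
The smooth fibres of $\pi$ are all isomorphic. A neighbourhood of $C$ is isomorphic to the product of $\C/\Gamma_0$ by a disc, with coordinates $(\zeta,w)$, in such a way that $\Gamma_0\subset\R+i\pi\Z$ and
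\[
M=\{\im(we^{-\zeta})=0\}.
\]
\end{lem}
\begin{proof}
The restriction of $d\pi$ to $T_\F$ is a non-zero section of $T_\F^*\otimes\pi^*T\PP^1$ near $C$, and it vanishes along $C$. Dividing it by the largest possible power of an equation of $C$, we get a non-zero section of a line bundle of degree zero on $C$. This section has no zero. So $\F$ is transverse to the fibres close to $C$ and distinct from it. Sliding along the leaves shows that these fibres are isomorphic, hence that the $j$-invariant is constant.

Trivialize $\pi$ near $C$, with coordinates $(z,w)$ and $C=\{w=0\}$. The foliation is spanned by a holomorphic vector field $\partial_z+v\,\partial_w$. The function $v$ depends only on $w$, vanishes at $0$, and is not identically zero. The holonomy of $C$ along a period $\gamma$ is the time $\gamma$ map of $v\,\partial_w$. It preserves the analytic arc $I=M\cap\{z=0\}$.

Choose $w$ so that $I$ is real, and write $v=cw^k+\cdots$ with $c\neq0$. If $k\geq2$, the holonomy is $w+\gamma cw^k+\cdots$, so $\gamma c$ is real for all periods $\gamma$. This is impossible, so $k=1$. After a change of the coordinate $w$, we have $v=cw$. The holonomy then consists of the homotheties of ratios $e^{c\gamma}$. These ratios are real, and they do not all have modulus one. An analytic arc invariant under such homotheties is a segment, which we may assume real. It remains to put $\zeta=cz$.
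\end{proof}

In particular the compact leaves are isolated, hence finite in number. Let $U\subset\PP^1$ be the set of regular values of $\pi$. Let $U^*\subset U$ be obtained by removing the images of the compact leaves.

\paragraph{Scrolls.} The vertical vector field $V=\partial_\zeta$ continues analytically over $U$. It has finitely many determinations, which differ by the monodromy of $\pi$. Near $C$, the real flow of $V$ preserves $M$, and its orbits are closed geodesics of the fibres.

By Lemma \ref{lem:curve}, the singular fibres meet $M$ in an analytic set of real dimension at most one. So $M\cap\pi^{-1}(U)$ is connected. By analytic continuation, near each of its points $M$ is preserved by the real flow of some determination of $V$. This determination then preserves $\F$. In a local trivialization, $\F$ is therefore defined by a non-vanishing form $a(w)\,d\zeta+b(w)\,dw$. Consequently:
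\begin{itemize}
\item[($*$)] at such a point, either the fibre is a leaf, or $\F$ is transverse to it.
\end{itemize}

It follows that $M\cap\pi^{-1}(U^*)\to U^*$ is a proper submersion, hence a fibre bundle. Its fibres are finite unions of closed geodesics, which are disjoint and so parallel. Their common direction is locally constant over $U^*$. The monodromy of $\pi$ thus preserves a real direction, and lies in $\{\pm1\}$. Lemma \ref{lem:kummer} provides $p\colon A\to B$.

On $A$, the field $V$ is a constant vector field, and its real flow is a circle subgroup $S$ of $\ker p$. Let $d\zeta$ be a holomorphic form on $A$ with $d\zeta(V)=1$. Let $M'$ be the preimage of $M$ in $A\setminus A[2]$. Its closure in $A$ is invariant under $S$.

Over a small disc of $B$ lying above $U^*$, the hypersurface $M'$ consists of finitely many sheets. On each sheet the foliation is defined by $d\zeta+p^*\theta_k$, with $\theta_k$ holomorphic. This form is real on the sheet, since it vanishes on the leaves and equals $1$ on $V$. Near a compact leaf all the $\theta_k$ coincide, by Lemma \ref{lem:local}. By analytic continuation they coincide everywhere, and they define a single form $\theta$. By Lemma \ref{lem:local} again, $\theta$ has a simple pole at the image of each compact leaf.

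It remains to examine a point $b\in B[2]$. By compactness, the closure of $M'$ meets $p^{-1}(b)$. It then contains an orbit of $S$ in this fibre, so $M'$ itself meets the fibre. The fibre is not a leaf, since $M$ contains no $(-2)$-curve. The argument for ($*$) shows that $\theta$ is holomorphic at $b$. Near $p^{-1}(b)$, the closure of $M'$ is thus a finite union of smooth hypersurfaces $\{\im(\zeta+\int\theta)=\text{constant}\}$.

None of these passes through a point of $A[2]$. Indeed, every complex line through such a point meets the tangent hyperplane in at least a real line. The closed set $M$ would then contain the corresponding exceptional curve, contrary to Lemma \ref{lem:curve}. So $M'$ is compact and $M$ is its image. This proves (b).

\paragraph{Hypersurfaces without compact leaves.} Suppose now that no leaf is compact. Let $\nu$ be a transverse invariant measure, which exists by Section \ref{sec:measure}. It has no atom, because the leaf of an atom would be compact.

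The support of $\nu$ contains a minimal set. If this set is not $M$, it is exceptional. By Sacksteder's theorem \cite{Sacksteder}, it then contains a fixed point of a contracting holonomy map, and this point is an atom of $\nu$. Hence all the leaves are dense and $\nu$ has full support. A holonomy germ preserves $\nu$ and the transverse orientation, so it is the identity.

Integrating $\nu$ gives a continuous function $x$ on the universal cover $\tilde M$. It is constant on the leaves and strictly monotone on transversals, and $x\circ\gamma=x+t(\gamma)$ for $\gamma\in\pi_1(M)$. Take a smooth flow on $M$ which is positively transverse to the leaves. By compactness, $x$ grows at least linearly along its orbits. This has two consequences.

First, $\tilde M$ is homeomorphic to $x^{-1}(c)\times\R$ for every $c$. So the level sets of $x$ are the leaves of $\tilde M$, and they are simply connected. Since the leaves of $M$ are dense, $t(\pi_1(M))$ is dense in $\R$, and $b_1(M)\geq2$.

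Secondly, the class $t$ is positive on all the asymptotic cycles of the flow. By Schwartzman's theorem \cite{Schwartzman}, the flow has a global cross-section $\Sigma$, which we may take connected. Thus $M$ fibres over the circle with fibre $\Sigma$. Projection along the flow identifies $T\Sigma$ with $T_\F|_\Sigma$, which is trivial. So $\Sigma$ is a torus. Since $b_1(M)\geq2$, the monodromy in $SL_2(\Z)$ has the eigenvalue $1$ and is unipotent. Hence $M$ is the $3$-torus or a Heisenberg nilmanifold. This proves (c) and completes the proof of Theorem \ref{thm:classification}.

\section{Linear hypersurfaces, in measure and in category}\label{sec:linear}

\paragraph{Linearization.} A real number $a$ is \emph{Diophantine} if there are $c,k>0$ such that $|na-m|\geq cn^{-k}$ for all integers $n\geq1$ and $m$. By the theorem of Herman and Yoccoz \cite{Herman,Yoccoz}, an analytic diffeomorphism of the circle with Diophantine rotation number is analytically conjugate to a rotation.

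\begin{prop}\label{prop:linearization}
Let $M\subset X$ be a Levi-flat $3$-torus without compact leaves. Suppose that $\pi_1(M)$ has a basis $\gamma_1,\gamma_2,\gamma_3$ whose periods $t_j=t(\gamma_j)$ are such that $t_1\neq0$ and $t_2/t_1$ is Diophantine. Then $M$ is linear.
\end{prop}
\begin{proof}
The function $x$ identifies the space of leaves of $\tilde M$ with $\R$. The local transversals give this space an analytic structure, for which $\pi_1(M)$ acts analytically. Its quotient by $\gamma_1$ is a circle, on which $\gamma_2$ acts with Diophantine rotation number. So $\gamma_2$ is a rotation in some analytic coordinate. By unique ergodicity, $x$ itself is an analytic coordinate.

The form $dx$ therefore extends to a closed holomorphic form $dw$ near $M$. Let $Z$ be the holomorphic vector field whose contraction with $\sigma$ is $dw$. It does not vanish and is tangent to the leaves. It defines an analytic action of $\C$ on $M$ whose orbits are the leaves. As the leaves of $\tilde M$ are simply connected, $\tilde M/\gamma_1\to\R/t_1\Z$ is an analytic principal $\C$-bundle. Such a bundle has an analytic section. We obtain analytic coordinates $(z,x)\in\C\times\R$ on $\tilde M$, with $z$ holomorphic on the leaves, in which
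\[
\gamma_j(z,x)=(z+c_j(x),\,x+t_j),\qquad c_1=0 .
\]
Since $\gamma_2$ commutes with $\gamma_1$, the function $c_2$ is $t_1$-periodic. By Fourier series and the Diophantine condition, there is an analytic $t_1$-periodic function $\phi$ such that $c_2(x)-\phi(x+t_2)+\phi(x)$ is constant. Replacing $z$ by $z-\phi(x)$, we make $c_2$ constant. Then $c_3$ is both $t_1$-periodic and $t_2$-periodic, hence constant. So $\pi_1(M)$ acts by translations.
\end{proof}

\paragraph{Periods on isotropic subgroups.} Let $\hat\D_L\subset(\Lambda\otimes\C)\setminus\{0\}$ be the cone over $\D_L$.

\begin{lem}\label{lem:submersion}
For every isotropic subgroup $W\subset\Lambda$, the map $\hat\D_L\to\operatorname{Hom}(W,\C)$ sending $\sigma$ to $q(\sigma,\cdot)$ is a holomorphic submersion.
\end{lem}
\begin{proof}
The tangent space at $\sigma$ is $\{\sigma,L\}^\perp$. We must therefore check that $W\otimes\C$ meets $\C\sigma+\C L$ trivially. If $v=a\sigma+bL$ lies in $W\otimes\C$, so does $\bar v$. Then $0=q(v,\bar v)=|a|^2q(\sigma,\bar\sigma)+|b|^2q(L,L)$, so $v=0$.
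\end{proof}

Note that $(W\otimes\R)\cap H^{1,1}$ is the kernel of the real linear map $q(\sigma,\cdot)\colon W\otimes\R\to\C$.

\begin{proof}[Proof of Theorem \ref{thm:linear} (1)]
Almost every real linear map from $\R$ or $\R^2$ to $\C$ is injective. Almost every real linear map from $\R^3$ to $\C$ has its kernel spanned by a vector $(1,a,a')$ with $a$ Diophantine. There are only countably many isotropic subgroups of $\Lambda$, and countably many bases in each. By Lemma \ref{lem:submersion}, almost every period therefore has the following two properties.
\begin{itemize}
\item If $W$ is isotropic of rank at most $2$, then $(W\otimes\R)\cap H^{1,1}=0$.
\item If $W$ is isotropic of rank $3$, then in every basis of $W$ the line $(W\otimes\R)\cap H^{1,1}$ is spanned by a vector $(1,a,a')$ with $a$ Diophantine.
\end{itemize}
Let $M$ be a Levi-flat hypersurface in a surface with such a period. By the first property and Lemma \ref{lem:curve}, it has no compact leaf. So we are in case (c) of Theorem \ref{thm:classification}. By \eqref{eq:ahlfors} and the first property, $W(M)$ has rank $3$. Hence $b_1(M)\geq3$, so $M$ is a $3$-torus and $\iota$ is injective. The periods $t_j$ are then the coordinates of the Ahlfors class in a basis of $W(M)$. By the second property, Proposition \ref{prop:linearization} applies.
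\end{proof}

\paragraph{Generic absence of linear hypersurfaces.}
\begin{proof}[Proof of Theorem \ref{thm:linear} (2)]
By the local Torelli theorem, $\D_L$ is covered by countably many open sets $O$ carrying a holomorphic family $(X_\xi)_{\xi\in O}$ of marked K3 surfaces whose period map is the identity. Fix one of them, and a Riemannian metric on the total space. Let $(K_n)$ be an exhaustion by compact sets of the space of bases of the real vector space $\C\times\R$. A basis generates a lattice $\Gamma$ and identifies $(\C\times\R)/\Gamma$ with $\mathbb T^3$.

Given $n\geq1$ and a homomorphism $\iota\colon H^1(\mathbb T^3,\Z)\to\Lambda$, let $F(n,\iota)$ be the set of $\xi\in O$ with the following property. There are a basis in $K_n$ and a holomorphic embedding $S(\Gamma,1/n)\to X_\xi$ which is $n$-bi-Lipschitz and induces $\iota$. By the Arzel\`a--Ascoli theorem, $F(n,\iota)$ is closed in $O$. If $X_\xi$ contains a linear Levi-flat hypersurface, $\xi$ lies in one of these countably many sets. It suffices to show that they have empty interior.

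Suppose that $F(n,\iota)$ contains a non-empty open set $O'$. For very general $\xi\in O'$, the Picard group of $X_\xi$ is contained in $\Q L$, so it has no non-zero isotropic class. The corresponding hypersurface has dense leaves. By Lemma \ref{lem:linear}, $\iota$ is injective, and its image $W$ is isotropic of rank $3$.

In $\operatorname{Hom}(W,\C)$, consider the homomorphisms whose image is a lattice of $\C$ without complex multiplication. They form a dense set. Indeed, one can perturb any real linear surjection $W\otimes\R\to\C$ to make its kernel rational, and then perturb the image lattice. By Lemma \ref{lem:submersion}, one of these homomorphisms is attained, up to a scalar, along a submanifold of $O'$ of complex dimension at least $17$. A Kummer surface has Picard number at least $16$, so the periods of Kummer surfaces lie in a countable union of submanifolds of dimension at most $4$. We can thus choose $\xi$ in our submanifold such that $X_\xi$ is not a Kummer surface.

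Let $M\subset X_\xi$ be a linear hypersurface inducing $\iota$. By \eqref{eq:ahlfors} and the injectivity of $\iota$, the line $\R t$ is rational, so the leaves are compact. By Lemma \ref{lem:linear}, they are fibres of an isotrivial fibration whose smooth fibre $E$ has no complex multiplication. So $\operatorname{Aut}(E,0)=\{\pm1\}$, and $X_\xi$ is a Kummer surface by Lemma \ref{lem:kummer}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:seven}]
The surface $X$ exists by \cite{ShiodaInose}, and it is projective. Its periods span the field $\Q(\sqrt{-7})$ over $\Q$, after rescaling $\sigma$. It is not a Kummer surface, since all the products in the transcendental lattice of a Kummer surface are even.

Suppose that $M\subset X$ is linear. As $H^{1,1}(X,\R)$ is a rational subspace, the line \eqref{eq:ahlfors} is rational. If the leaves were dense, $\iota$ would be injective and $\R t$ would be rational, which is absurd. So the leaves are compact, and $X$ has an isotrivial elliptic fibration. By Lemma \ref{lem:kummer}, its smooth fibre has an automorphism of order $3$ or $4$ fixing the origin.

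This automorphism acts on the Jacobian fibration, which is a K3 surface, and multiplies its $2$-form by $e^{2i\pi/3}$ or by $i$. Since $X$ is projective, it has a dominant rational map to this Jacobian surface. The periods of the two surfaces therefore span the same $\Q$-vector space, up to a scalar. So $\Q(\sqrt{-7})$ is stable under multiplication by $e^{2i\pi/3}$ or by $i$, which is false.
\end{proof}

\appendix
\section*{Appendix: Solving the vortex equation}

\begin{proof}[Proof of Lemma \ref{lem:vortex}]
For a real $(1,1)$-form $\alpha$, define $\tr\alpha$ by $\alpha\wedge H=(\tr\alpha)H^2$. Put
\[
\Delta=\tr\ddb,\qquad b=\tr\beta_0\geq0,\qquad f=\tr F_0 .
\]
The function $f$ is smooth on $Y$, and $\Delta$ is elliptic without term of order zero. The maximum principle and the elliptic estimates \cite{GT} apply in the uniformizing charts. For $h=e^uh_0$, equation \eqref{eq:vortex} reads
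\begin{equation}\label{eq:scalar}
\Delta u=b\,(e^u-1)-f .
\end{equation}

The closure of each component of $Y\setminus M$ is compact and has a smooth non-empty boundary. On it, solve the linear Dirichlet problem $\Delta v=-\sup|f|$, with $v=0$ on the boundary. Then $0\leq v\leq C|\rho|$. Since $b\geq0$, the function $v$ is a supersolution of \eqref{eq:scalar} and $-v$ is a subsolution.

For small $\delta>0$, the function $b$ is smooth on $\{|\rho|\geq\delta\}$. Monotone iteration gives a solution $u_\delta$ of \eqref{eq:scalar} on this set, with zero boundary values and $|u_\delta|\leq v$. By interior estimates, a subsequence converges as $\delta\to0$ to a smooth solution $u$ on $Y\setminus M$. It satisfies $|u|\leq C|\rho|$.

We now improve this bound. Write \eqref{eq:scalar} as $(\Delta-bc)u=-f$, where $c=(e^u-1)/u$ is positive and tends to $1$ along $M$. The function $a=\tr(i\partial\rho\wedge\bar\partial\rho)$ is positive near $M$. Since $\beta_0=2e^{y^2k}\,i\partial y\wedge\bar\partial y/y^2$, we have
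\[
b=\frac{2a+O(\rho)}{\rho^2},\qquad
\Delta|\rho|^{7/4}=\Big(\frac{21}{16}\,a+O(\rho)\Big)|\rho|^{-1/4}.
\]
As $21/16<2$, there is $\delta_0>0$ such that $(\Delta-bc)|\rho|^{7/4}\leq-1$ on $\{0<|\rho|\leq\delta_0\}$. Choose $C_1\geq\sup|f|$ such that $|u|\leq C_1|\rho|^{7/4}$ on $\{|\rho|\geq\delta_0\}$. Since $u$ tends to $0$ along $M$, the maximum principle applied to $C_1|\rho|^{7/4}\pm u$ gives this inequality everywhere.

Equation \eqref{eq:scalar} then yields $|\Delta u|\leq C|\rho|^{-1/4}$. Cover $\{\delta\leq|\rho|\leq2\delta\}$, with bounded multiplicity, by balls of radius a small fixed multiple of $\delta$. By the rescaled interior $W^{2,2}$ estimate, the mean value of $|\nabla^2u|$ on each ball is at most
\[
C\big(\delta^{-2}\sup|u|+\sup|\Delta u|\big)=O(\delta^{-1/4}),
\]
the suprema being taken on the ball of twice the radius. The total volume of the balls is $O(\delta)$, which gives the second estimate.
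\end{proof}

\end{document}
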